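\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\CN}{\mathcal N}
\newcommand{\CE}{\mathcal E}
\newcommand{\CM}{\mathcal M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lp}{\lessapprox}
\newcommand{\hg}{\widehat{\gamma}}

\begin{document}

\title[Explicit bounds for the $L^2$-critical NLS in 1d]
{Global bounds with explicit dependence on the mass for the defocusing
$L^2$-critical nonlinear Schr\"odinger equation in $\R$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove quantitative global bounds for the defocusing quintic
Schr\"odinger equation on the line, for arbitrary data of mass $M$.
For $0\le s\le1$ the $\dot H^s$ norm grows, over all time, by at most a
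power of $1+M$, and our power is optimal for $s$ close to $1$. The
space-time $L^6$ norm is at most exponential in a power of $1+M$. This
makes Dodson's scattering theorem effective. The new ingredients are a
modified energy and an almost Morawetz estimate which depend only on
relative frequencies. No compactness argument is used.
\end{abstract}
\maketitle

\section{Introduction}

We consider the initial value problem
\begin{equation}\label{nls}
iu_t+u_{xx}=|u|^4u,\qquad u(0)=u_0\in H^s(\R),\qquad (t,x)\in\R\times\R .
\end{equation}
Its solutions conserve the mass $M=\|u(t)\|_2^2$ and, when it is finite, the
energy $\frac12\|u_x\|_2^2+\frac16\|u\|_6^6$. The scaling of the equation
leaves the mass unchanged. The problem is locally well-posed for $s\ge0$
\cite{cw}, and a bound for $\|u\|_{L^6_{t,x}}$ implies global existence,
persistence of regularity and scattering; see \cite{tt}.

Global solutions below the energy space were first constructed with the
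$I$-method of Colliander, Keel, Staffilani, Takaoka and Tao
\cite{ckstt1,ckstt2}. Tzirakis \cite{tz} reached $s>4/9$. De Silva,
Pavlovi\'c, Staffilani and Tzirakis \cite{dpst} added an almost Morawetz
estimate and proved global well-posedness for $1/3<s<1$, with
\begin{equation}\label{old}
\sup_{0\le t\le T}\|u(t)\|_{H^s}\le C(1+T)^{\frac{s(1-s)}{2(3s-1)}}.
\end{equation}
Dodson \cite{do} then proved that $\|u\|_{L^6(\R^2)}\le C(M)$ for all data in
$L^2$. It follows that the $\dot H^s$ norm grows at most by a factor $C_s(M)$.
His proof rules out a minimal counterexample, and it gives no rate for either
constant. Recently Wang \cite{wa} found a direct proof of the analogous
theorem in $\R^2$, by a modified energy and bilinear virial estimates; the
theorems stated there do not specify a dependence on the mass. We know of no
earlier explicit bound for $C(M)$, or for $C_s(M)$ with $0<s<1$.

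We prove the following result.

\begin{thm}\label{main}
There is an absolute constant $C_0$ such that for every $u_0\in L^2(\R)$ the
solution of \eqref{nls} is global and
\begin{equation}\label{scat}
\int_\R\int_\R|u|^6\,dx\,dt\le\exp\big(C_0(1+M)^{C_0}\big).
\end{equation}
If $u_0\in H^s(\R)$ with $0\le s\le1$, then moreover
\begin{equation}\label{sob}
\sup_{t\in\R}\|u(t)\|_{\dot H^s}\le
C_s\,(1+M)^{\max\{s,\;C_0(1-s)\}}\,\|u_0\|_{\dot H^s},
\end{equation}
where $C_s$ depends only on $s$.
\end{thm}

The constant $C_0$ can be computed from the proof; we have not optimized it.
Estimate \eqref{sob} replaces \eqref{old} by a bound that is uniform in time
and polynomial in the data. It is not a consequence of \eqref{scat}, from
which the usual iteration gives only a double exponential. In the opposite
direction we have:

\begin{prop}\label{lower}
For every large $M$ there is a solution of mass $M$ with $u_0\in C_c^\infty$,
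\[
\iint|u|^6\,dx\,dt\ge cM^2,\qquad
\sup_t\|u(t)\|_{\dot H^s}\ge cM^s\|u_0\|_{\dot H^s}\quad(0\le s\le1).
\]
\end{prop}

Thus a power of $M$ is necessary in \eqref{sob} for every $s>0$, and our
power is optimal for $s\ge C_0/(1+C_0)$. We do not determine the optimal
power for smaller $s$. Nor do we decide the natural question whether
\eqref{scat} can be improved to a polynomial bound.

Let us describe the two tools. For large data the mass may gather near many
distant frequencies, so that no cutoff centered at one frequency is adapted to
the solution. We therefore measure only differences of frequencies. The
\emph{pair energy} $e_K(t)$ is the mass of the pairs of frequencies at
distance $O(K)$, weighted by the square of that distance divided by $K^2$.
With a sextic correction it is almost conserved. The correction is in the
spirit of the second modified energy of \cite{ckstt2,tz,dpst}.

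The second tool is an almost Morawetz estimate for a bilinear space-time
quantity $Y_K(J)$, which measures the interactions at relative frequency $K$
during the time interval $J$. It descends from the interaction Morawetz
estimate of \cite{ckstt3} and the bilinear virial identity of Planchon and
Vega \cite{pv}. The use of frequency localized Morawetz identities to bound
products of translates of a solution over long times follows Ifrim and Tataru
\cite{it}, who treated small data. Large data arguments that couple such
bounds with a modified energy appear in \cite{sz,wa}.

The proof runs as follows. The two tools show that if $Y_N(J)$ is at most a
small power of $(1+M)^{-1}$ for all $N\ge K$, and $Y_K(J)$ reaches this
threshold, then the pair energy at a scale comparable to $K$ is bounded below
at \emph{every} time in $J$. We then cut $J$ into a bounded number of pieces,
keep the one with the largest $L^6$ norm, and pass to a lower scale. Since
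$\sum_Ke_K(t)\lesssim M^2$, this can be repeated only polynomially many times,
which gives \eqref{scat}. Nested intervals were used in a similar way by
Bourgain \cite{bo} and Tao \cite{tao} for the radial energy-critical problem.
If instead the mass at high frequencies is small initially, then the threshold
is never reached at those frequencies. This gives \eqref{sob}.

\subsection*{Organization of the paper}
Section 2 contains the notation and the fixed-time multilinear estimates. In
Section 3 we bound the increment of the modified energy, and in Section 4 we
prove the almost Morawetz estimate. Theorem \ref{main} is proved in Section 5
and Proposition \ref{lower} in Section 6.

\section{Notation and preliminaries}

\subsection{Notation}
The constants in $\lesssim$, $\sim$ and $O(\cdot)$ are absolute; they may
depend on the fixed cutoff functions. We write
\[
X\lp Y\qquad\text{for}\qquad X\le C(1+M)^CY ,
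\]
with $C$ absolute. A \emph{threshold} is a number $c(1+M)^{-C}\le1$ with
absolute $c,C>0$. Unless stated otherwise, $K$ and $N$ range over
$2^{\mathbb Z}$. The Fourier transform is unitary, $D=-i\partial_x$, and
$\check f$ is defined by $f(k)=\int\check f(h)e^{ihk}dh$. A \emph{bump} is a
real function taken from a fixed bounded subset of $C_c^\infty(\R)$.

Fix even bumps $\chi$ and $g$ as follows: $0\le\chi\le1$, $\chi=1$ on
$[-1,1]$ and $\chi=0$ outside $[-2,2]$; $g\ge0$, $g=0$ outside $[-1,1]$ and
$\int g^6=1$. Put
\[
S_L=\chi(D/L),\quad u_\eta=g(D-\eta)u,\quad \kappa(x)=\la x\ra^{-10},\quad
\omega=\la\cdot\ra^{-5/4}*|\check g|^2 .
\]
Then $\omega$ is even, $\omega(z)\sim\la z\ra^{-5/4}$, and $\widehat\omega$ is
supported in $[-2,2]$.

Let $\sigma=\int\xi^2g^6<1$. Choose an even bump $\psi_0$ which equals
$\xi^2-\sigma$ on $[0,10]$, is positive on $[1,30)$, is convex on
$[20,\infty)$ and vanishes on $[30,\infty)$. Then $\psi=\psi_0*g^6$ is a
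nonnegative bump, $\psi(\xi)=\xi^2$ for $|\xi|\le9$, and $\psi\gtrsim1$ for
$9\le|\xi|\le21$.

Solutions with Schwartz data are global and remain Schwartz. By the standard
stability theory \cite{cw,tt}, a uniform $L^6_{t,x}$ bound for these solutions
allows passage to the limit in $L^2$ or $H^s$. It is therefore enough to prove
Theorem \ref{main} for them. From now on $u$ is such a solution and $J$ is a
compact time interval.

\subsection{Definition of the functionals}
Set
\[
\rho=|u|^2,\qquad \gamma_z(x)=u(x+z)\overline{u(x)},\qquad
d\mu(\xi)=|\widehat u(\xi)|^2d\xi .
\]
Since
\begin{equation}\label{amb}
\hg_z(k)=\frac1{\sqrt{2\pi}}\int e^{iz\xi}\,\widehat u(\xi)\,
\overline{\widehat u(\xi-k)}\,d\xi,
\end{equation}
Plancherel's theorem in $z$ gives
\begin{equation}\label{moyal}
\iint f(k)|\hg_z(k)|^2dz\,dk=\iint f(\xi-\eta)\,d\mu(\xi)d\mu(\eta).
\end{equation}
We shall also use that
\begin{equation}\label{sym}
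\int e^{ihk}|\hg_z(k)|^2dk
=\int u(x+h+z)\,\overline{u(x+h)}\,\overline{u(x+z)}\,u(x)\,dx
\end{equation}
is symmetric in $h$ and $z$. Define
\begin{align*}
e_K(t)&=\iint\psi\Big(\frac{\xi-\eta}K\Big)d\mu(\xi)d\mu(\eta),\\
y_K(t)&=\iint K^2\omega(Kz)\min\Big(1,\frac{k^4}{K^4}\Big)|\hg_z(k)|^2dz\,dk,
\qquad Y_K(J)=\int_Jy_K\,dt .
\end{align*}
Let $Y_K^\flat(J)$ be the part of $Y_K(J)$ that comes from $|k|\le K$. These
quantities are Galilean invariant, and the scaling
$u\mapsto K^{-1/2}u(t/K^2,x/K)$ carries the scale $K$ to the scale $1$.
Directly from the definitions,
\begin{equation}\label{easy}
\sum_Ke_K(t)\lesssim M^2,\qquad Y_{K/2}(J)\le C_1Y_K(J),\qquad
\lim_{K\to\infty}Y_K(J)=0,
\end{equation}
with an absolute $C_1\ge1$. For $L\ge1$ we have
$\omega(z)\lesssim L^{5/4}\omega(Lz)$, so the part of $Y_K$ with $|k|\ge LK$
is $O(L^{-3/4}Y_{LK})$. We may thus fix a power of two $L_0>1$ such that
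\begin{equation}\label{split}
Y_K(J)\le CY^\flat_{L_0K}(J)+\tfrac12Y_{L_0K}(J).
\end{equation}

Until Section 5 we work at the scale $1$. Put $\rho_\flat=S_1\rho$,
$\rho_\sharp=\rho-\rho_\flat$, and define the following functions of time:
\begin{gather*}
\lambda=e_1^{1/2},\qquad\lambda_N=\min(NM,\lambda),\\
F_N=\iint_{|k|\sim N}\omega(z)|\hg_z(k)|^2dz\,dk,\qquad
\Sigma_p=\sum_{N\lesssim1}N^pF_N,\\
Z=\iint_{|k|\ge1}\omega(z)|\hg_z(k)|^2dz\,dk
+\|\rho_\sharp\|_2^2+\|\rho_\sharp\|_{5/2}^{5/2}.
\end{gather*}
The constants in $|k|\sim N$ and $N\lesssim1$ are taken large enough for the
finitely many applications below. Note that $\lambda\lesssim M$, and that
$\lambda_N\le(NM)^\theta\lambda^{1-\theta}$ for $0\le\theta\le1$.

\subsection{Bilinear estimates}
Carlson's inequality $\|f\|_1^4\lesssim\|f\|_2^2\|(\xi-c)f\|_2^2$, applied to
$f=1_I\widehat u$ with $c$ the barycenter of $\mu|_I$, gives
\[
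\Big(\int_I|\widehat u|\Big)^4\lesssim\int_I\int_I(\xi-\eta)^2d\mu(\xi)d\mu(\eta).
\]
We use this for intervals of length at most $2$, together with Bernstein's
inequality. For a bump $a$, $N\lesssim1$ and $\eta\in\R$ we obtain
\begin{equation}\label{sup}
\Big\|a\Big(\frac{D-\eta}N\Big)u\Big\|_\infty^2\lesssim\lambda_N,
\qquad\int\|u_\eta\|_\infty^4\,d\eta\lesssim\lambda^2 .
\end{equation}

\begin{lem}\label{bil}
{\rm(a)} Let $N\lesssim1$ and $v_j=a_j((D-\eta)/N)u$, where $a_1,a_2$ are
bumps whose supports are at distance $\gtrsim1$. Then
\[
\int\|v_1(\cdot+h)v_2\|_2^2\,\frac{d\eta}N\lesssim\la Nh\ra^2N^{-1/4}F_N .
\]
The same bound holds if on the left $h$ is replaced by $h\pm z$ and the result
is integrated against $\omega(z)dz$.

{\rm(b)} $\iint_{|\eta-\eta'|\ge3}\|u_\eta u_{\eta'}\|_2^2\,d\eta\,d\eta'\lesssim Z$.

{\rm(c)} If $a$ is a bump supported in $[-L+1,L-1]$, with $L$ fixed, then
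\[
\|(a(D)u)(\cdot+h)\,(1-S_L)u\|_2^2\lesssim\la h\ra^2Z .
\]
\end{lem}

\begin{proof}
For real multipliers $p,q$ write
$p(\xi)q(\xi-k)=\int\Theta_k(z)e^{iz\xi}dz$. By \eqref{amb}, the Fourier
transform of $(p(D)u)(\cdot+h)\overline{q(D)u}$ at $k$ is
$\int\Theta_k(z)\hg_{z+h}(k)\,dz$. In (c) we have
$|\Theta_k(z)|\lesssim\kappa(z)1_{|k|\ge1}$, and the Cauchy--Schwarz
inequality gives the claim.

In (a), $\Theta_k(z)$ is $e^{-i\eta z}$ times a function that is independent
of $\eta$ and is $O(N\kappa(Nz)1_{|k|\sim N})$. By Plancherel's theorem in
$\eta$, the left side is at most a constant times
\[
\iint_{|k|\sim N}N\kappa(N(z-h))|\hg_z(k)|^2dz\,dk .
\]
Now use $N\kappa(N(z-h))\lesssim\la Nh\ra^2N^{-1/4}\omega(z)$ and, for the
second assertion, $\omega*\omega\lesssim\omega$. For (b), make the same
computation with $j=\eta-\eta'$ fixed. Then
$|\Theta_k(z)|\lesssim\kappa(z)1_{|k-j|\le2}$, and we integrate over $|j|\ge3$.
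\end{proof}

\begin{lem}\label{dens}
We have
\begin{equation}\label{Z}
\int_JZ\,dt\lp\sup_{N\ge1}Y_N(J).
\end{equation}
At each time there is a function $G$ such that
\begin{equation}\label{G}
\kappa*\rho\lesssim\lambda+G,\qquad0\le G\lesssim M,\qquad\|G\|_2^2\lesssim Z .
\end{equation}
\end{lem}

\begin{proof}
Let $f\ge0$ be a bump that equals $1$ for $1\le|k|\le4$ and vanishes near
$0$. By the symmetry \eqref{sym}, used twice,
\begin{align*}
\int f|\widehat\rho|^2dk&=\iint\check f(z)|\hg_z(k)|^2dz\,dk\\
&=\iint\big(\check\chi(z)f(k)+\check f(z)(1-\chi(k))\big)|\hg_z(k)|^2dz\,dk
\lesssim y_1 .
\end{align*}
Let $A=\sup_{N\ge1}Y_N(J)$ and $\rho_N=(S_{2N}-S_N)\rho$. By scaling,
$\|\rho_N\|_{L^2(J\times\R)}^2\lesssim A/N$ for $N\ge1$. Since
$|\rho_N|\lesssim NM$, also
$\|\rho_N\|_{L^{5/2}(J\times\R)}\lp A^{2/5}N^{-1/5}$. Summing over $N\ge1$
bounds the last two terms of $Z$. The first term is at most $y_1$. This proves
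\eqref{Z}.

Next, $\int|u_\eta|^2d\eta$ is a constant multiple of $|\check g|^2*\rho$, and
so is $O(M)$. By \eqref{sup}, its square is at most $C\lambda^2+G_0^2$, where
$G_0^2=\iint_{|\eta-\eta'|\ge3}|u_\eta u_{\eta'}|^2d\eta\,d\eta'$. Since
$\kappa\lesssim\kappa*|\check g|^2$, Lemma \ref{bil}(b) gives \eqref{G} with
$G=\kappa*G_0$.
\end{proof}

\subsection{Multilinear estimates}
For $n\in\{6,8,10\}$ and $\xi\in\R^n$ let
\[
k=\xi_1-\xi_2+\dots-\xi_n,\qquad d=\max_{i,j}|\xi_i-\xi_j| .
\]
For a symbol $m$ define
\[
T_m(x)=(2\pi)^{-n/2}\int m(\xi)e^{ixk}\,\widehat u(\xi_1)
\overline{\widehat u(\xi_2)}\cdots\overline{\widehat u(\xi_n)}\,d\xi,
\]
so that $T_1=|u|^n$. We say that $m$ is \emph{adapted to $N$} if it is
supported in $d\sim N$ and $|\partial^\alpha m|\lesssim_\alpha N^{-|\alpha|}$.
We say that $m$ has \emph{order $p$} if it is supported in $d\lesssim1$, has
bounded derivatives, and satisfies $|m|\lesssim d^p$. A dyadic partition of
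unity in the distance to the diagonal writes a symbol of order $p$ as
$\sum_{N\lesssim1}N^pm_N$, with $m_N$ adapted to $N$.

\begin{lem}\label{mult}
Let $m$ be adapted to $N\lesssim1$. Then
\begin{equation}\label{L2}
\|T_m\|_2^2\lesssim NM\lambda_N^{n-3}N^{-1/4}F_N .
\end{equation}
If in addition $|k|\le cd$ on the support of $m$, for a small absolute $c$,
then
\begin{equation}\label{L1}
\|T_m\|_1\lesssim\lambda_N^{(n-4)/2}N^{-1/4}F_N .
\end{equation}
Estimate \eqref{L1} remains true if the last two factors $u$, $\bar u$ in
$T_m$ are translated by $z$ and the left side is integrated against
$\omega(z)dz$.
\end{lem}

\begin{proof}
By a partition of unity, translated continuously along the diagonal, $m$ is a
sum of $O(1)$ terms $\int m_\eta\,d\eta/N$. Here $m_\eta$ is supported in a
product of intervals $\eta+NI_j$, and the $I_j$ are independent of $\eta$ and
as short as we please. By Fourier inversion,
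\[
m_\eta(\xi)=\prod_ja_j\Big(\frac{\xi_j-\eta}N\Big)
\int_{\R^n}W_\eta(h)e^{ih\cdot\xi/N}dh,\qquad|W_\eta(h)|\lesssim\la h\ra^{-100},
\]
where $a_j$ is a bump supported in the double of $I_j$. With
$v_j=a_j((D-\eta)/N)u$, each term contributes to $|T_m(x)|$ at most a constant
times
\[
\iint\la h\ra^{-100}\prod_j|v_j(x+h_j/N)|\,\frac{d\eta}N\,dh .
\]
Two of the $a_j$ have separated supports. We apply Lemma \ref{bil}(a) to this
pair, $\int\|v_j\|_\infty^2d\eta/N\lesssim NM$ to a third factor, and
\eqref{sup} to the others. The Cauchy--Schwarz inequality in $\eta$ gives
\eqref{L2}.

If $|k|\le cd$, there are two disjoint pairs of frequencies, each at distance
$\gtrsim d$. Indeed, let $|\xi_i-\xi_j|=d$. If the other frequencies have
diameter at least $cd$, we are done. Otherwise they lie within $cd$ of a point
$\xi_*$, and $k=\pm(\xi_i-\xi_*)\pm(\xi_j-\xi_*)+O(cd)$. One of the two
differences is at least $d/2$ in size, so both are at least $d/4$. We then
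pair $\xi_i$ and $\xi_j$ with two of the other frequencies. Applying Lemma
\ref{bil}(a) to both pairs, and \eqref{sup} to the remaining factors, gives
\eqref{L1} and its translated form.
\end{proof}

The integral $\int T_m\,dx$ depends only on the restriction of $m$ to the
hyperplane $k=0$. Suppose that this restriction has order $p$. We extend it by
orthogonal projection and cut each dyadic piece off to $|k|\le cd$. Then
\eqref{L1} gives
\begin{equation}\label{form}
\Big|\int T_m\,dx\Big|\lesssim\sum_{N\lesssim1}N^{p-1/4}\lambda_N^{(n-4)/2}F_N ,
\end{equation}
and likewise for the translated form.

The last lemma of this section removes the distant frequencies from the
nonlinearity.

\begin{lem}\label{trunc}
Let $a_1,a_2$ be bumps supported in $[-L,L]$, with $L\ge1$ fixed. There is a
real $q\in C_c^\infty(\R^5)$, equal to $1$ on $[-10L,10L]^5$, with the
following property. Let $\CN_\eta$ be obtained from $|u|^4u$ by inserting the
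multiplier $q(\xi_1-\eta,\dots,\xi_5-\eta)$. Then, for all $\eta,h\in\R$,
\[
\int|(a_1(D-\eta)u)(x+h)|\;|a_2(D-\eta)(|u|^4u-\CN_\eta)(x)|\,dx
\lp\la h\ra^2\lambda^{1/2}Z .
\]
\end{lem}

\begin{proof}
Replacing $u$ by $e^{-i\eta x}u$, we may take $\eta=0$. Let $S'=S_{100L}$,
$S''=S_{1000L}$, and
\[
w=S_{10L}u,\quad f=u-w,\quad f'=(1-S')u,\quad \CN_0=(S'|S''u|^2)^2w .
\]
This defines $q$. Put $r=S'(\rho-|S''u|^2)$. The operator $a_2(D)$ annihilates
$\rho_\flat^2f$ and $\rho_\flat w(1-S')\rho$. Hence
$a_2(D)(|u|^4u-\CN_0)=a_2(D)(B_1+B_2+B_3)$, where
\begin{gather*}
B_1=\rho_\sharp(\rho_\sharp+2\rho_\flat)f,\qquad
B_2=\big((1-S')\rho_\sharp\big)\big((1+S')\rho_\sharp\big)w,\\
B_3=r\,\big(S'\rho+S'|S''u|^2\big)w .
\end{gather*}
It suffices to estimate $\int v|B_j|$, with $v=\kappa*|(a_1(D)u)(\cdot+h)|$.
By \eqref{sup}, $v+|w|\lesssim\lambda^{1/2}$. Therefore
$\int v|B_2|\lesssim\lambda Z$.

For $B_1$ we use $|\rho_\flat|\lesssim\lambda+G$ and
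$|f|\lesssim|\rho_\sharp|^{1/2}+M^{1/2}$. Lemma \ref{bil}(c) and \eqref{G} give
\begin{align*}
\int v|B_1|&\lesssim\lambda\|vf\|_2\|\rho_\sharp\|_2
+\lambda^{1/2}\int\big(|\rho_\sharp|^{1/2}+M^{1/2}\big)|\rho_\sharp|
\big(|\rho_\sharp|+G\big)\\
&\lp\la h\ra\lambda Z+\lambda^{1/2}Z .
\end{align*}

Finally, $u=S'u+f'$ and $S''u=S'u+S''f'$, and $S'$ annihilates
$S'u\cdot\overline{(1-S'')f'}$. Hence $r=S'(|f'|^2-|S''f'|^2)$, so that
$|r|\lesssim R:=\kappa*|f'|^2\lesssim M$. By Lemma \ref{bil}(c),
$\int v^2R\lesssim\la h\ra^2Z$ and $\int|w|^2R\lesssim Z$. Thus
\[
\int v|B_3|\lesssim\int v|w|R(\lambda+G)
\lesssim\la h\ra\lambda Z+\lambda^{1/2}M^{1/2}\|wR^{1/2}\|_2\|G\|_2 .
\]
Since $\lambda\lp\lambda^{1/2}$, the lemma follows.
\end{proof}

\section{The modified energy}

\subsection{Corrected moments of $\mu$}
Let $a_0$ be a translate of a bump, plus a constant, and let $a=a_0*g^6$. We
define
\[
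E_a=\int a\,d\mu+\frac16\int a_0''(\eta)\|u_\eta\|_6^6\,d\eta .
\]

\begin{lem}\label{mom}
For every translate $f$ of a bump, and for $a$ as above,
\begin{align}
\Big|\frac d{dt}\int f\,d\mu\Big|&\lp\Sigma_{11/4}+\lambda^{1/2}Z,\label{mom1}\\
\Big|\frac d{dt}E_a\Big|&\lp\lambda\Sigma_{11/4}+\lambda^{1/2}Z .\label{mom2}
\end{align}
\end{lem}

\begin{proof}
By Galilean invariance and conservation of mass we may assume that $f$ and
$a_0$ are bumps. For a large fixed $L$,
\[
\frac d{dt}\int f\,d\mu=2\,\mathrm{Im}\int\overline{S_Lu}\;f(D)(|u|^4u)\,dx .
\]
By Lemma \ref{trunc} we can replace $|u|^4u$ by $\CN_0$, with an error
$\lp\lambda^{1/2}Z$. We symmetrize the resulting symbol in the odd and in the
even variables. This leaves $\int T_{m_f}dx$, where $m_f$ is smooth and
compactly supported on the hyperplane $k=0$, and for $d\le1$
\begin{equation}\label{taylor}
m_f=\frac i3\sum_{j=1}^6(-1)^{j+1}f(\xi_j)
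=\frac i6f''(\xi_1)\sum_{j=1}^6(-1)^{j+1}\xi_j^2+O(d^3).
\end{equation}
Here we used Taylor's formula at $\xi_1$, and the fact that on $k=0$ the last
sum equals $\sum(-1)^{j+1}(\xi_j-\xi_1)^2$. So $m_f$ has order $2$, and
\eqref{mom1} follows from \eqref{form} and $\lambda_N\le NM$.

The correction term in $E_a$ is $\int T_\nu\,dx$, with
\[
\nu=\frac16\int a_0''(\eta)\prod_{j=1}^6g(\xi_j-\eta)\,d\eta
=\frac16a''(\xi_1)+O(d).
\]
The linear part of the equation contributes to its derivative the symbol
$-i\nu\sum(-1)^{j+1}\xi_j^2$. By \eqref{taylor}, the sum of this symbol and
$m_a$ has order $3$ on $k=0$. By \eqref{form} it contributes
$O(\lambda\Sigma_{11/4})$.

The nonlinear part of the equation contributes
\[
\int a_0''(\eta)\,\mathrm{Im}\int|u_\eta|^4\overline{u_\eta}\;
g(D-\eta)(|u|^4u)\,dx\,d\eta .
\]
We replace $|u|^4u$ by $\CN_\eta$, with an error $\lp\lambda^{5/2}Z$. What
remains is the imaginary part of a $10$-linear form with a real, smooth,
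compactly supported symbol. Conjugation exchanges the odd and even variables,
so this imaginary part is a form whose symbol vanishes on the diagonal. By
\eqref{form} it is $\lesssim\sum N^{3/4}\lambda_N^3F_N\lp\lambda\Sigma_{11/4}$.
\end{proof}

\subsection{The modified pair energy and its increment}
Define
\[
\CE=e_1+\frac13\iint\psi_0''(\xi-\eta)\|u_\xi\|_6^6\,d\xi\,d\mu(\eta).
\]

\begin{prop}\label{energy}
We have $e_1-Ce_1^2\le\CE$ and $|\CE|\lp e_1$. Moreover
\[
\Big|\frac{d\CE}{dt}\Big|\lp\lambda\Sigma_{11/4}+\lambda^{1/2}Z .
\]
\end{prop}

\begin{proof}
By \eqref{sup}, $\|u_\xi\|_6^6\lesssim e_1\|u_\xi\|_2^2$. This gives the upper
bound. The negative part $(\psi_0'')_-$ is supported in $10\le|\xi|\le20$, so
$(\psi_0'')_-*g^2\lesssim\psi$. Hence the correction is at least $-Ce_1^2$.
Since $\psi$ is even,
\[
\frac{d\CE}{dt}=2\int\frac{dE_{\psi(\cdot-\eta)}}{dt}\,d\mu(\eta)
+\frac13\int\|u_\xi\|_6^6\,
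\frac d{dt}\Big(\int\psi_0''(\xi-\eta)\,d\mu(\eta)\Big)d\xi .
\]
Apply \eqref{mom2} to the first term. For the second, use \eqref{mom1} and
$\int\|u_\xi\|_6^6d\xi\lesssim\lambda^2M$.
\end{proof}

\section{The almost Morawetz estimate}

\begin{thm}\label{mor}
Let $b$ be an odd bump with $kb(k)\ge0$. Then
\begin{multline*}
\int_J\iint\omega(z)\,kb(k)\,|\hg_z(k)|^2dz\,dk\,dt\\
\lp\sup_{t\in J}\iint|b(\xi-\eta)|\,d\mu(\xi)d\mu(\eta)
+\int_J\big(\lambda^{3/4}\Sigma_2+\lambda^{1/2}Z\big)dt .
\end{multline*}
\end{thm}

\begin{proof}
Let $\Psi(z)=\int_0^z\omega$. This function is odd and bounded, its Fourier
transform is supported in $[-2,2]$, and $|\widehat\Psi(k)|\lesssim1/|k|$ for
$k\neq0$. The Morawetz action is
\begin{align}
\CM&=\iint\Psi(z)b(k)|\hg_z(k)|^2dz\,dk\notag\\
&=\int\check b(h)\iint\Psi(x-y)\gamma_h(x)\overline{\gamma_h(y)}\,dx\,dy\,dh ,
\label{action}
\end{align}
where the second form comes from \eqref{sym}. By \eqref{moyal},
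$|\CM|\lesssim\iint|b(\xi-\eta)|d\mu\,d\mu$.

For a free solution, \eqref{amb} gives
\begin{equation}\label{free}
|\hg_z(t,k)|=|\hg_{z-2tk}(0,k)| .
\end{equation}
So the linear part of the equation contributes exactly
$2\iint\omega(z)kb(k)|\hg_z(k)|^2$ to $d\CM/dt$. It remains to show that the
nonlinear contribution is nonnegative, up to an error
$\lp\lambda^{3/4}\Sigma_2+\lambda^{1/2}Z$. Because $\Psi$ and $\check b$ are
odd, the substitution $(x,y,h)\mapsto(y+h,x+h,-h)$ shows that the two factors
in \eqref{action} contribute equally. We treat $\gamma_h(x)$.

\medskip
\emph{Step 1: Truncation.}
For a symbol $m(\xi_1,\dots,\xi_8)$, let $T_m(x,y)$ be defined like $T_m$,
with the first six factors evaluated at $x$ and the last two at $y$. In this
proof $k$ and $d$ refer to $\xi_1,\dots,\xi_6$. Put
\[
\Lambda_\Psi(m)=\iint\Psi(x-y)T_m(x,y)\,dx\,dy,
\]
and define $\Lambda_\omega$ in the same way. These forms depend only on the
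values of $m$ on $\Gamma=\{k+\xi_7-\xi_8=0\}$, and
$\Lambda_\Psi(ikm)=-\Lambda_\omega(m)$. The contribution to be estimated is
$\Lambda_\Psi(m)$, where
\begin{align}
m&=\frac i3\sum_{j=1,3,5}b(\xi_j-\xi_8)
-\frac i3\sum_{j=2,4,6}b(\xi_j+k-\xi_8)\notag\\
&=-\frac{2i}3\,k\,b'(\xi_1-\xi_8)+O(d^2).\label{msym}
\end{align}

Since $b$ and $\widehat\Psi$ have compact support, the four frequencies in
\eqref{action} lie within $O(1)$ of each other. Write the factor
$\overline{u(y+h)}$ as $c\int\overline{u_\eta(y+h)}\,d\eta$. For each $\eta$
we may then replace $u$ by $v_\eta=\chi((D-\eta)/L)u$ in the other three
factors, with $L$ large and fixed. When the time derivative falls on one of
the two factors at $x$, we use Lemma \ref{trunc} to replace $|u|^4u$ by
$\CN_\eta$. As $\int\|u_\eta\|_2\|v_\eta\|_2\,d\eta\lesssim M$, the total error
is $\lp\lambda^{1/2}Z$.

After symmetrization we are left with $\Lambda_\Psi(m^\flat)$. On $\Gamma$,
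the symbol $m^\flat$ has bounded derivatives, is supported where all eight
frequencies are within $O(1)$ of each other, and equals $m$ for $d\le1$. Let
$\theta$ be a smooth function of the differences of $\xi_1,\dots,\xi_6$, equal
to $1$ for $d\le1$ and to $0$ for $d\ge2$. Put
$\nu=\theta\,b'(\xi_1-\xi_8)$. By \eqref{msym},
\[
\Lambda_\Psi(m^\flat)=\tfrac23\Lambda_\omega(\nu)+\Lambda_\Psi(m'),\qquad
m'=m^\flat+\tfrac{2i}3k\nu=O(d^2).
\]

\medskip
\emph{Step 2: The main term.}
Let $\nu_0=c\int\prod_{j=1}^8g(\xi_j-\eta)\,d\eta$, with $c>0$ chosen so that
$\nu_0=1$ on the diagonal. Then
\[
\Lambda_\omega(\nu_0)
=c\iiint\omega(x-y)|u_\eta(x)|^6|u_\eta(y)|^2dx\,dy\,d\eta\ge0,
\]
and $b'(0)\ge0$. On $\Gamma$, the difference $\nu-b'(0)\nu_0$ is a symbol of
order $1$ in eight variables. The translated form of \eqref{form} gives
\[
|\Lambda_\omega(\nu-b'(0)\nu_0)|\lesssim\sum_{N\lesssim1}N^{3/4}\lambda_N^2F_N
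\lp\lambda^{3/4}\Sigma_2 .
\]

\medskip
\emph{Step 3: The remainder.}
Regard $m'$ as a function of $\xi_1,\dots,\xi_6,\xi_8$, and apply Fourier
inversion in $\xi_8$. Since $|\xi_8-\xi_1|\lesssim1$ on the support, we obtain
\[
\Lambda_\Psi(m')=\int\kappa(h)\int T_{m_h}\cdot(\Psi*\overline{\gamma_h})\,dx\,dh ,
\]
where $m_h$ is a symbol of order $2$ in six variables, uniformly in $h$. Write
$m_h=\sum_{N\lesssim1}N^2m_{h,N}$. Split each $m_{h,N}$ smoothly into a part
with $|k|\le cd$ and a part with $|k|\sim N$.

For the first part we use \eqref{L1} and $|\Psi*\overline{\gamma_h}|\lesssim M$.
Its contribution is $\lesssim N^2M\lambda_NN^{-1/4}F_N$. For the second part,
only the frequencies of $\gamma_h$ of size $\sim N$ matter. By \eqref{L2}, the
bound on $\widehat\Psi$, and $\kappa\lesssim\omega$, its contribution is
\[
\lesssim N^2\big(NM\lambda_N^3N^{-1/4}F_N\big)^{1/2}N^{-1}F_N^{1/2}
\lesssim N^2M\lambda_NN^{-1/4}F_N .
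\]
Since $\lambda_N\le(NM)^{1/4}\lambda^{3/4}$, the sum over $N$ is
$\lp\lambda^{3/4}\Sigma_2$. Integrating $d\CM/dt$ over $J$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Combining the two estimates}

\begin{prop}\label{key}
There is a threshold $\delta_1$ with the following property. Let
$A=\sup_{N\ge1}Y_N(J)$ and $e=\sup_Je_1$, and suppose that $A,e\le\delta_1$.
Then
\begin{align}
Y_1^\flat(J)&\lp e^{7/8}+e^{1/4}A,\label{k1}\\
\int_J\big(\lambda\Sigma_{11/4}+\lambda^{1/2}Z\big)dt
&\lp e^{13/16}A^{3/8}+e^{1/4}A,\label{k2}\\
e&\lp e_1(t_0)+A^{4/3}\qquad\text{for every }t_0\in J.\label{k3}
\end{align}
\end{prop}

\begin{proof}
Let $X=\int_J\Sigma_2\,dt$, which is finite. We first apply Theorem \ref{mor}
with $b(k)=k\chi(k)$. By the Cauchy--Schwarz inequality,
$\iint|b|\,d\mu\,d\mu\le Me^{1/2}$. The part of $X$ with $|k|\ge1$ is $O(A)$.
Using \eqref{Z}, we get
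\[
X\lp e^{1/2}+e^{3/8}X+A .
\]
If $\delta_1$ is small enough, then $X\lp e^{1/2}+A$.

Next we take $b(k)=k^3\chi(k)$, for which $|b|\lesssim\psi$. We obtain
$Y_1^\flat\lp e+e^{3/8}X+e^{1/4}A$, and hence \eqref{k1}.

Since $\int_J\Sigma_4\,dt\lesssim A$, H\"older's inequality gives
\[
\int_J\Sigma_{11/4}\,dt\lesssim X^{5/8}A^{3/8}\lp e^{5/16}A^{3/8}+A .
\]
Together with \eqref{Z}, this proves \eqref{k2}. Finally, Proposition
\ref{energy} and \eqref{k2} give
\[
e\le2\sup_J\CE\lp e_1(t_0)+e^{13/16}A^{3/8}+e^{1/4}A .
\]
Young's inequality turns this into \eqref{k3}.
\end{proof}

\begin{cor}\label{vis}
There is a threshold $\delta\le\delta_1$ with the following property. Let
$t_0\in J$, and suppose that $A=\sup_{N\ge K}Y_N(J)\le\delta$. If
$e_K(t_0)\le\delta$, then $\sup_Je_K\le\delta_1$. In any case,
\begin{equation}\label{visible}
Y_K(J)\le\tfrac34A+C(1+M)^Ce_{L_0K}(t_0)^{7/8}.
\end{equation}
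\end{cor}

\begin{proof}
Suppose that $e_K(t_0)\le\delta$. On any subinterval that contains $t_0$ and
on which $e_K\le\delta_1$, the rescaled form of \eqref{k3} gives
$e_K\le\delta_1/2$, provided $\delta$ is small enough. The first assertion
follows by continuity.

If $e_{L_0K}(t_0)>\delta$, then \eqref{visible} is trivial. Otherwise
Proposition \ref{key} applies at the scale $L_0K$. By \eqref{k1}, \eqref{k3}
and Young's inequality,
\[
Y^\flat_{L_0K}(J)\lp e_{L_0K}(t_0)^{7/8}+A^{7/6}.
\]
Insert this in \eqref{split}. For small $\delta$, the term containing
$A^{7/6}$ is at most $A/4$.
\end{proof}

The corollary remains true if $\delta$ is decreased. We decrease it so that
the next lemma holds as well.

\begin{lem}\label{small}
If $Y_N(J)\le\delta$ for all $N$, then $\int_J\int|u|^6dx\,dt\le1$.
\end{lem}

\begin{proof}
If not, we may shrink $J$ so that the integral equals $1$. Write the symbol
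$1$ in six variables as a sum, over all $N$, of symbols adapted to $N$.
Rescaling each piece to $N=1$ and applying \eqref{form}, we get
$\int|u|^6dx\lesssim\sum_Ne_N^{1/2}y_N$. Therefore
\begin{equation}\label{one}
1\lesssim\delta^{1/2}\Big(\sum_N\sup_Je_N\Big)^{1/2}
\Big(\sum_NY_N(J)\Big)^{1/2}.
\end{equation}
We claim that the last two factors are $\lp1$. Define them for a pair
$u_1,u_2$ by using $d\mu_1d\mu_2$ in $e_N$ and $u_1(\cdot+z)\overline{u_2}$ in
$Y_N$. They are seminorms in each argument. For free solutions with data
$f_1,f_2$, the analogues of \eqref{moyal} and \eqref{free} give
\[
\int_\R|\hg_z(t,k)|^2dt=\frac1{2|k|}\int|\widehat{f_1}(\xi)|^2
|\widehat{f_2}(\xi-k)|^2d\xi .
\]
Since $\sum_N\psi(k/N)\lesssim1$ and $\sum_N(N/|k|)\min(1,k^4/N^4)\lesssim1$,
both seminorms are $\lesssim\|f_1\|_2\|f_2\|_2$. The same is true for free
solutions cut off to time intervals.

The Strichartz estimate for the admissible pairs $(5,10)$ and $(6,6)$ reads
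\[
\|u\|_{L^5_tL^{10}_x(J\times\R)}\lesssim M^{1/2}+\|u\|_{L^6(J\times\R)}^5 .
\]
Thus $\||u|^4u\|_{L^1_tL^2_x(J\times\R)}\lp1$. Duhamel's formula and
Minkowski's inequality now prove the claim. So \eqref{one} is false once the
threshold $\delta$ is small enough.
\end{proof}

\subsection{The space-time bound}
Let $\delta'=\delta/C_1$, with $C_1$ as in \eqref{easy}, and let $J_0$ be any
compact interval. We construct nested intervals $J_i$ and decreasing scales
$K_i$ such that
\begin{equation}\label{quiet}
Y_N(J_i)\le\delta'\qquad\text{for all }N\ge K_i .
\end{equation}
A suitable $K_0$ exists by \eqref{easy}.

Suppose that $J_i$ and $K_i$ are given. If $Y_N(J_i)\le\delta'$ for all $N$,
we stop. Otherwise let $K_{i+1}<K_i$ be the largest scale with
$Y_{K_{i+1}}(J_i)>\delta'$. By \eqref{easy},
\[
\delta'<Y_{K_{i+1}}(J_i)=\sup_{N\ge K_{i+1}}Y_N(J_i)\le\delta .
\]
Hence \eqref{visible} gives a threshold $\delta''$ such that
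\begin{equation}\label{seen}
e_{L_0K_{i+1}}(t)\ge\delta''\qquad\text{for every }t\in J_i .
\end{equation}
Divide $J_i$ into at most $C_1+1$ intervals on each of which
$Y_{K_{i+1}}\le\delta'$. Let $J_{i+1}$ be one on which the integral of $|u|^6$
is largest. Then \eqref{quiet} holds for $i+1$.

If $J_n$ has been constructed, choose $t\in J_n$. By \eqref{seen} and
\eqref{easy},
\[
n\delta''\le\sum_{i=1}^ne_{L_0K_i}(t)\lesssim M^2 .
\]
So the construction stops at some $n\lp1$. By Lemma \ref{small},
\[
\int_{J_0}\int|u|^6\le(C_1+1)^n\int_{J_n}\int|u|^6\le(C_1+1)^n .
\]
As $J_0$ was arbitrary, this proves \eqref{scat}.

\subsection{The Sobolev bound}
For any real $K>0$ put
\[
\tau_K(t)=\int\min(1,\xi^2/K^2)\,d\mu(\xi).
\]

\begin{lem}\label{tail}
There is a threshold $\varepsilon\le(1+M)^{-1}$ such that, if
$\tau_K(0)\le\varepsilon$, then
\[
\sup_{t\in\R}\tau_K(t)\lesssim\tau_K(0)+K^{-2}\|S_{32K}u_0\|_6^6 .
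\]
\end{lem}

\begin{proof}
By scaling and time reversal we may take $K=1$ and $t\ge0$. Let
$\tau=\tau_1(0)$. Then $e_N(0)\lesssim M\tau$ for all $N\ge1$. The function
$A(T)=\sup_{N\ge1}Y_N([0,T])$ is continuous, by \eqref{easy}, and $A(0)=0$. As
long as $A(T)\le\delta$, we can apply \eqref{visible} with $t_0=0$ at every
scale $N\ge1$. Taking the supremum over $N$ gives
\[
A(T)\lp\tau^{7/8}.
\]
If $\varepsilon$ is small, the right side, including its constant, is at most
$\delta/2$. So this bound holds for all $T$. By Corollary \ref{vis} and
\eqref{k3}, $\sup_{t\ge0}e_1\lp\tau$. Then \eqref{k2} gives
\begin{equation}\label{flux}
\int_0^\infty\big(\lambda\Sigma_{11/4}+\lambda^{1/2}Z\big)dt
\lp\tau^{73/64}+\tau^{9/8}.
\end{equation}

Choose a smooth even $a_0$ which equals $\xi^2-\sigma$ on $[0,10]$, is at
least $1$ on $[10,\infty)$ and is constant on $[20,\infty)$. Then
$a=a_0*g^6\sim\min(1,\xi^2)$. By \eqref{mom2} and \eqref{flux}, for small
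$\varepsilon$,
\[
E_a(t)\le E_a(0)+\tau\lesssim\tau+\|S_{32}u_0\|_6^6 .
\]
On the other hand $a_0''\ge0$ on $[-10,10]$. Hence the correction term in
$E_a(t)$ is at least $-Ce_1(t)\,\mu(\{|\xi|\ge9\})$. Since $e_1$ is small,
$E_a(t)\gtrsim\tau_1(t)$.
\end{proof}

We now prove \eqref{sob}. The case $s=0$ is conservation of mass. The case
$s=1$ follows from conservation of energy and
$\|f\|_6^6\lesssim\|f\|_2^4\|f_x\|_2^2$. Let $0<s<1$, and allow constants to
depend on $s$. We have
\begin{equation}\label{Hs}
\|u(t)\|_{\dot H^s}^2=c_s\int_0^\infty K^{2s}\tau_K(t)\,\frac{dK}K .
\end{equation}
If $M\le\varepsilon$, put $K_*=0$. Otherwise choose $K_*>0$ with
$\tau_{K_*}(0)=\varepsilon$. In both cases Lemma \ref{tail} applies for
$K>K_*$.

For such $K$ we have $e_K(0)\lesssim M\varepsilon\le1$. By the rescaled form
of \eqref{sup}, $|S_{32K}u_0|\lesssim\min(K^{1/2},u_0^*)$, where $u_0^*$ is the
Hardy--Littlewood maximal function of $u_0$. We integrate first in $K$, and
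then use the maximal theorem and the Gagliardo--Nirenberg inequality:
\[
\int_{K_*}^\infty K^{2s-2}\|S_{32K}u_0\|_6^6\,\frac{dK}K
\lesssim\int(u_0^*)^{2+4s}dx\lesssim M^{2s}\|u_0\|_{\dot H^s}^2 .
\]
So the range $K>K_*$ contributes $O((1+M)^{2s}\|u_0\|_{\dot H^s}^2)$ to
\eqref{Hs}.

For $K\le K_*$ we use $\tau_K(t)\le\min\big(M,(K_*/K)^2\tau_{K_*}(t)\big)$. By
Lemma \ref{tail}, this range contributes at most a constant times
\[
M^{1-s}\big(K_*^2\tau_{K_*}(t)\big)^s
\lesssim M^{1-s}(K_*^2\varepsilon)^s+M^{1-s}\|S_{32K_*}u_0\|_6^{6s}.
\]
Since $K_*^{2s}\varepsilon\le\|u_0\|_{\dot H^s}^2$, the first term is at most
$(M/\varepsilon)^{1-s}\|u_0\|_{\dot H^s}^2$.

If $s\ge1/3$, Sobolev embedding and interpolation give
$\|u_0\|_6^{6s}\lesssim M^{3s-1}\|u_0\|_{\dot H^s}^2$. Then the second term is
$O(M^{2s}\|u_0\|_{\dot H^s}^2)$. If $s<1/3$, we use
$\|S_{32K_*}u_0\|_6^6\lesssim M^2K_*^2\varepsilon$. Then the second term is at
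most $CM^{2s}$ times the first, and $2s\le1-s$. Altogether,
\[
\|u(t)\|_{\dot H^s}^2\lesssim
\big((1+M)^{2s}+(1+M)^{C(1-s)}\big)\|u_0\|_{\dot H^s}^2 ,
\]
with an absolute $C$ in the exponent. This is \eqref{sob}, and Theorem
\ref{main} is proved. \qed

\section{Proof of Proposition \ref{lower}}

Fix $\varphi\in C_c^\infty((-1,1))$ with $\|\varphi\|_2=1$, and let
$u_0=\sqrt M\varphi$. Then $\|u_0\|_{\dot H^s}^2\sim M$ for $0\le s\le1$, and
conservation of energy gives $\|u_x(t)\|_2^2\lesssim M^3$. The local mass
$\ell(t)=\int\chi|u|^2dx$ satisfies $\ell(0)=M$,
$\ell^3\lesssim\|u\|_6^6$, and
\[
|\ell'(t)|=2\Big|\mathrm{Im}\int\chi'\,\bar uu_x\,dx\Big|
\lesssim\|u(t)\|_{H^{1/2}}^2\lesssim M^2 .
\]
Hence $\ell\ge M/2$ for $0\le t\le c/M$, and $\iint|u|^6\gtrsim M^2$.

The pseudoconformal conservation law
\[
\|(x+2it\partial_x)u(t)\|_2^2+\tfrac43t^2\|u(t)\|_6^6=\|xu_0\|_2^2\le M
\]
gives $\ell(t)^3\lesssim M/t^2$. So $\ell(C/M)\le M/2$ for a large absolute
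$C$. It follows that $|\ell'(t_1)|\gtrsim M^2$ at some time $t_1$, and
therefore $\|u(t_1)\|_{\dot H^{1/2}}^2\gtrsim M^2$. The function
$s\mapsto\log\|u(t_1)\|_{\dot H^s}^2-(1+2s)\log M$ is convex. It is bounded
above at $s=0$ and $s=1$, and bounded below at $s=1/2$. Hence it is bounded
below on $[0,1]$, uniformly in $M$. Thus
$\|u(t_1)\|_{\dot H^s}\gtrsim M^s\|u_0\|_{\dot H^s}$. \qed

\end{document}
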